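\documentclass[notitlepage]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newtheorem*{theorem*}{Theorem}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Autf}{\operatorname{Autf}}
\newcommand{\Gal}{\operatorname{Gal}_L}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\acl}{\operatorname{acl}^{\mathrm{eq}}}
\newcommand{\mon}{\mathfrak{C}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Lascar Strong Types in Simple Pseudofinite Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct an explicit sequence of finite graphs with a zero-one law whose limit theory is simple, has Lascar strong types different from strong types, and does not eliminate hyperimaginaries. More precisely, the Lascar groups of simple pseudofinite theories of graphs are exactly the compact metrizable groups. A connected one can be induced by automorphisms of the approximating finite structures if and only if it is abelian.
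\end{abstract}

This article concerns hyperimaginaries in those simple theories which arise from finite structures. A complete theory with infinite models is \emph{pseudofinite} if each of its sentences has a finite model. A sequence of finite structures has a \emph{zero-one law} if the truth value of each sentence along the sequence is eventually constant. The eventually true sentences then form the \emph{limit theory}.

The independence theorem of Kim and Pillay \cite{kp} holds for Lascar strong types, and the canonical bases of Hart, Kim and Pillay \cite{hkp} are hyperimaginaries. Their work raised two questions about a simple theory: whether its Lascar strong types are just strong types, and whether it eliminates hyperimaginaries. Both answers are positive for supersimple theories \cite{bpw}, and the first is positive for low theories \cite{buechler,shami}. Pourmahdian and Wagner \cite{pw} gave a counterexample outside first-order logic, and a first-order counterexample has appeared very recently.

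\begin{fact}[\cite{noehi}, Theorem 1]
\label{recent}
There is a complete simple one-based theory which does not eliminate bounded hyperimaginaries.
\end{fact}

Fact \ref{recent} makes no assertion about finite models, and for pseudofinite theories the known results point the other way. Pseudofinite fields, smoothly approximable structures \cite{ch} and ultraproducts of asymptotic classes \cite{ms} are supersimple. The condition (A) on pseudofinite dimension, from which Garc\'ia, Macpherson and Steinhorn derive simplicity, also gives lowness \cite{gms}. So whenever simplicity is obtained from one of these counting hypotheses, Lascar strong types are strong types.

We settle the pseudofinite case of both questions in Theorem \ref{main} and Proposition \ref{graphs}:

\begin{theorem*}
Let $G$ be a compact metrizable group. There is a sequence of finite graphs with a zero-one law whose limit theory $T$ is simple and has Lascar group topologically isomorphic to $G$.

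If $G$ is not profinite, then Lascar strong types over $\emptyset$ differ from strong types in $T$, and $T$ does not eliminate bounded hyperimaginaries.
\end{theorem*}

No other group can occur, since the Lascar group of a countable simple theory is compact and metrizable. Without the requirements of simplicity and pseudofiniteness, the realization of all compact groups is due to Bouscaren, Lascar and Pillay (see \cite{ziegler}).

The non-abelian case should be compared with the situation for groups. Nikolov, Schneider and Thom \cite{nst}, proving a conjecture of Pillay, showed that every compactification of a pseudofinite group has abelian identity component. Our theorem shows that Lascar groups of pseudofinite theories obey no such restriction. The restriction returns when the symmetry is required to come from the finite structures, as we show in Proposition \ref{symmetry}:

\begin{theorem*}
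A connected compact metrizable group $G$ is abelian if and only if some ultraproduct of finite structures $F_N$ has a simple theory with Lascar group $G$, in such a way that the ultraproduct of the groups $\Aut(F_N)$ maps onto the Lascar group.
\end{theorem*}

The proofs do not use Fact \ref{recent}, and the finite structures are built without any random choices. We use finite digraphs of large girth in which small sets have common predecessors. The device of coloring by such a digraph, so that every small configuration has a member to which no other member refers, is used by Lockhart \cite{lockhart}, following Carter, to prove that Henson graphs and other free amalgamation limits are pseudofinite. Our elements also refer to lists of other elements whose lengths grow from one level to the next, a feature familiar from Casanovas' simple theory which is not low \cite{casanovas}.

\section{Notation}

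Throughout, $G$ is a compact metrizable group with identity $e$, and languages are countable and one-sorted. By the usual convention, monster models are saturated of a fixed large cardinality $\kappa=\kappa^{<\kappa}$, and ``small'' means of cardinality less than $\kappa$.

The substructure generated by $A$ is written $\gen{A}$. Substructures may be empty. All our function symbols are unary, so a union of substructures is a substructure.

In a digraph, $u$ is a \emph{predecessor} of $v$ if $u\to v$. A loop counts as a directed cycle of length one.

\section{Compact Groups and Finite Digraphs}

Here we fix the data from which the structures are built. The following lemma is the geometric core of the construction: a small set has a center which is considerably closer to its points than the bound on its diameter.

\begin{lemma}
\label{center}
There are continuous bi-invariant pseudometrics $d_0\le d_1\le\cdots$ on $G$ which together separate points, and reals $\eta_n>0$ with $100\eta_{n+1}\le\eta_n$, with the following property. If $P\subseteq G$ is finite and has $d_n$-diameter at most $101\eta_n$, then there is $h\in G$ with $d_n(h,u)\le 80\eta_n$ for all $u\in P$.
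\end{lemma}

\begin{proof}
By the Peter--Weyl theorem, some sequence of finite-dimensional unitary representations separates the points of $G$. Let $\rho_n$ be the direct sum of the first $n+1$ of them, and put $d_n(u,v)=\|\rho_n(u)-\rho_n(v)\|$, using the Hilbert--Schmidt norm. Then $K=\rho_n(G)$ is a compact smooth submanifold of a Euclidean space.

Let $Q\subseteq K$ be finite and non-empty, of diameter at most $\epsilon$. By Jung's theorem, the center $v$ of the smallest ball containing $Q$ lies in the convex hull of $Q$, and the radius of this ball is at most $\epsilon/\sqrt2$. Let $H$ be the affine tangent space of $K$ at some $q\in Q$. For small $\epsilon$, every point of $Q$ is within $O(\epsilon^2)$ of $H$, and hence so is $v$. Every point of $H$ within $\epsilon$ of $q$ is within $O(\epsilon^2)$ of $K$. The implied constants depend only on $K$. Thus some point of $K$ is within $\epsilon/\sqrt2+O(\epsilon^2)$ of all of $Q$. As $101/\sqrt2<80$, every sufficiently small $\eta_n$ works, and we choose these numbers recursively.
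\end{proof}

By compactness the $d_n$ induce the topology of $G$, and a sequence which is Cauchy for every $d_n$ converges. By bi-invariance, $d_n(u^{-1},v^{-1})=d_n(u,v)$ and $d_n(uu',vv')\le d_n(u,v)+d_n(u',v')$.

\begin{lemma}
\label{rounding}
There are finite sets $\Lambda_n=\Lambda_n^{-1}\subseteq G$ and maps $r_n:G\to\Lambda_n$ and $[\,\cdot\,]_n:G\to\Lambda_n$ such that for all $u\in G$:
\begin{enumerate}
\item $r_n(e)=e$, $r_n(u^{-1})=r_n(u)^{-1}$ and $d_n(r_n(u),u)\le\eta_n$;
\item $[u]_n=r_n([u]_{n+1})$, $[u^{-1}]_n=[u]_n^{-1}$ and $\lim_n [u]_n=u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=\{u:u^2=e\}$. Choose a finite symmetric set $\Lambda_n\ni e$ which is $\eta_n$-dense in $G$ for $d_n$, and such that $\Lambda_n\cap I$ is $\eta_n$-dense in $I$. Define $r_n$ on $I$ with values in $I$ and with $r_n(e)=e$. Define it on one member of each remaining pair $\{u,u^{-1}\}$, and extend by inversion.

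Let $[u]_n$ be the limit of $r_nr_{n+1}\cdots r_N(u)$ in the finite set $\Lambda_n$, as $N$ runs along a fixed non-principal ultrafilter. The two identities follow, and $d_n([u]_n,u)\le\sum_{j\ge n}\eta_j\le2\eta_n$.
\end{proof}

\begin{fact}[\cite{digraphs}; for a short proof see \cite{lockhart}, Lemma 2.4]
\label{digraph}
For all $k\ge2$ and $g\ge3$ there is a finite digraph with no directed cycle of length at most $g$, in which every set of at most $k$ vertices has a common predecessor.
\end{fact}

We fix such a digraph $D_n$ for $k=g=n+3$.

\section{Simple Theories and Lascar Groups}

We recall the facts we need about a complete theory $T$ with monster model $\mon$. One definition of simplicity is that every complete type in finitely many variables does not divide over some countable subset of its domain. We also use the following criterion.

\begin{fact}[\cite{kp}, Theorem 4.2]
\label{kimpillay}
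Suppose that $A\perp_CB$ is an automorphism-invariant relation on small subsets of $\mon$ which has symmetry, transitivity (in both directions), finite character, local character and extension. Suppose also that it satisfies the independence theorem over models: if $M\prec\mon$, $B_1\perp_MB_2$, $\bar a_1\equiv_M\bar a_2$ and $\bar a_i\perp_MB_i$ for $i=1,2$, then there is $\bar a$ with $\bar a\equiv_{MB_i}\bar a_i$ for $i=1,2$ and $\bar a\perp_MB_1B_2$. Then $T$ is simple and $\perp$ is forking independence.
\end{fact}

Let $\Autf(\mon)$ be the group generated by the pointwise stabilizers of the small elementary submodels. Its orbits are the \emph{Lascar strong types} over $\emptyset$, and the \emph{Lascar group} is $\Gal(T)=\Aut(\mon)/\Autf(\mon)$.

\begin{fact}[\cite{kp,lp,ziegler}]
\label{lascar}
Let $\bar m$ enumerate a countable $M\prec\mon$. The class of $\sigma$ in $\Gal(T)$ depends only on $\tp(\sigma\bar m/M)$. The topology of $\Gal(T)$ is the quotient topology from the compact metrizable space of all these types. If $T$ is simple then $\Gal(T)$ is Hausdorff, and hence metrizable. An automorphism whose class lies in the identity component of $\Gal(T)$ fixes $\acl(\emptyset)$ pointwise.
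\end{fact}

A \emph{hyperimaginary} is a class of a $\emptyset$-type-definable equivalence relation. It is \emph{bounded} if its orbit is small, and it is \emph{eliminated} if it is fixed by the same automorphisms as some sequence of imaginaries.

\section{Main Theorem}

\begin{theorem}
\label{main}
There is a sequence of finite structures $F_N$ with a zero-one law whose limit theory $T$ has quantifier elimination, is simple, and has $\Gal(T)$ topologically isomorphic to $G$.

If $G$ is not profinite, then there are two elements with the same strong type and different Lascar strong types over $\emptyset$, and some bounded hyperimaginary is not eliminated.
\end{theorem}

We begin with an outline. The structures have levels $S_0,S_1,\ldots$. Each element of a level has a position in $G$, which is not named in the language. A pair in $S_n$ carries a label in $\Lambda_n$ which approximates its relative position. Labels which simply rounded relative positions would define an order when $G$ is the circle. We therefore let each element override its labels with a few others, by means of a list which we call its chart.

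The difficulty is that the existence of an element with prescribed labels must be a first-order condition, and cannot depend on exact positions. We impose two tolerances on a chart, one on single entries and one on pairs of entries. They are chosen so that a prescription can be met exactly when it passes the test on pairs, which involves only labels one level further down. This is the content of Lemma \ref{key}, and it gives quantifier elimination. Simplicity and the Lascar group then follow from an amalgamation lemma. A finite model is obtained by starting from a finite net in $G$ at level $N$ and building the levels $N-1,\ldots,0$ in turn.

We now give the details.

\begin{definition}
\label{description}
Suppose $S_{n+1}$ is a set with maps $\chi:S_{n+1}\to D_{n+1}$ and $\lambda_{n+1}:S_{n+1}^2\to\Lambda_{n+1}$. A \emph{description of level $n$} consists of a \emph{color} in $D_n$, a \emph{core} $b\in S_{n+1}$, and a \emph{chart}. The chart is an ordered set $Y\subseteq S_{n+1}$ with $|Y|\le n$ together with a map $\ell:Y\to\Lambda_n$. We require, for all $y,y'\in Y$:
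\begin{enumerate}
\item[(D1)] $\chi(b)\to\chi(y)$ in $D_{n+1}$;
\item[(D2)] $d_n(\ell(y),\lambda_{n+1}(b,y))\le90\eta_n$;
\item[(D3)] $d_n(\ell(y)\lambda_{n+1}(y,y'),\ell(y'))\le100\eta_n$.
\end{enumerate}
\end{definition}

The empty chart is allowed with any color and any core.

The language $L$ has the following finitely many \emph{symbols of level $n$}, for each $n$:
\begin{itemize}
\item a unary predicate $S_n$;
\item a binary predicate for each element of $\Lambda_n$, expressing the \emph{label} $\lambda_n(x,y)$ of a pair in $S_n$;
\item a unary predicate for each color in $D_n$ together with a sequence of at most $n$ elements of $\Lambda_n$, expressing the color $\chi(x)$ and the sequence of chart values of $x\in S_n$;
\item $n+1$ unary function symbols, giving the core of $x\in S_n$ and the successive points of its chart.
\end{itemize}
Predicates of level $n$ hold only inside $S_n$. A function symbol fixes $x$ when it has no intended value at $x$. We write $cx$ for the core of $x$ and $\ell_x:Y_x\to\Lambda_n$ for its chart.

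\begin{definition}
Let $T_0$ be the universal theory which includes the conventions just made, says that the $S_n$ are disjoint, and says the following for all $n$ and all $x,y,z\in S_n$.
\begin{enumerate}
\item[(T1)] The element $x$ has exactly one description of level $n$, and the pair $(x,y)$ has exactly one label. Moreover $\lambda_n(x,x)=e$ and $\lambda_n(y,x)=\lambda_n(x,y)^{-1}$.
\item[(T2)] The label is given by
\[
\lambda_n(x,y)=
\begin{cases}
\ell_x(cy)&\text{if }cy\in Y_x,\\
\ell_y(cx)^{-1}&\text{if }cx\in Y_y,\\
r_n(\lambda_{n+1}(cx,cy))&\text{otherwise.}
\end{cases}
\]
\item[(T3)] $d_n(\lambda_n(x,y)\lambda_n(y,z),\lambda_n(x,z))\le300\eta_n$.
\end{enumerate}
Let $T$ be $T_0$ together with the following axioms, for all $n$.
\begin{enumerate}
\item[(T4)] Every description of level $n$ belongs to infinitely many elements.
\item[(T5)] $S_n$ is non-empty, and for all $x\in S_n$ and $u\in\Lambda_n$ there is $y\in S_n$ with $d_n(\lambda_n(x,y),u)\le101\eta_n$.
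\end{enumerate}
\end{definition}

The first two cases of (T2) exclude each other, by (D1). In all three cases, (D2) and Lemma \ref{rounding} give
\begin{equation}
\label{step}
d_n(\lambda_n(x,y),\lambda_{n+1}(cx,cy))\le90\eta_n.
\end{equation}
So in any structure satisfying (T1) and (T2), the limit
\[
g(x,y)=\lim_{j\to\infty}\lambda_{n+j}(c^jx,c^jy)
\]
exists for $x,y\in S_n$. Summing (\ref{step}) over the levels $n,n+1,\ldots$ gives
\begin{equation}
\label{error}
d_n(\lambda_n(x,y),g(x,y))\le100\eta_n.
\end{equation}
In particular, a label of level $n+1$ is within $\eta_n$ of the corresponding value of $g$ for $d_n$.

A \emph{position function} is a map $p:\bigcup_nS_n\to G$ such that $p(cx)=p(x)$, and $g(x,y)=p(x)^{-1}p(y)$ whenever $x$ and $y$ have the same level.

\begin{lemma}
\label{position}
A structure satisfying (T1) and (T2) satisfies (T3) if and only if it has a position function. Any two position functions differ by left multiplication by an element of $G$.
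\end{lemma}

\begin{proof}
A position function gives (T3) by (\ref{error}). For the other assertions, note that $g(cx,cy)=g(x,y)$. We may therefore define $g(x,y)$ for elements of different levels by passing to iterated cores at a common level. Every position function satisfies $p(x)^{-1}p(y)=g(x,y)$ for all such pairs, which gives uniqueness. If (T3) holds, then taking limits gives $g(x,y)g(y,z)=g(x,z)$, so $p(x)=g(x_0,x)$ is a position function for any fixed $x_0\in\bigcup_nS_n$.
\end{proof}

Next we build the finite structures.

\begin{definition}
\label{finite}
For $N\ge2$, an \emph{$N$-seed} is a finite set $P$ with maps $p:P\to G$ and $\lambda:P^2\to\Lambda_N$ such that $p(P)$ is $\eta_N$-dense for $d_N$, and
\[
\lambda(x,x)=e,\qquad\lambda(y,x)=\lambda(x,y)^{-1},\qquad d_N(\lambda(x,y),p(x)^{-1}p(y))\le\eta_N.
\]
Given a seed, the structure $F_N$ is the disjoint union of levels $S_0,\ldots,S_N$, defined as follows. Let $S_N=P\times D_N\times\{1,\ldots,N\}$. Labels on $S_N$ come from the first coordinate and colors from the second; charts are empty, and the function symbols of level $N$ are the identity. For $n=N-1,\ldots,0$, let $S_n$ have exactly $N$ elements for each description of level $n$ over $S_{n+1}$, and define $\lambda_n$ by (T2).
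\end{definition}

Seeds exist: take $P=\Lambda_N$, let $p$ be the inclusion, and put $\lambda(x,y)=r_N(x^{-1}y)$. We fix any sequence of seeds.

\begin{lemma}
\label{fmp}
Each axiom of $T$ holds in $F_N$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
Let $n<N$. Then (T1) and (T2) hold at level $n$, and (T4) holds with ``at least $N$'' in place of ``infinitely many''. Define $p$ on $S_N$ through the first coordinate, and on the other levels by $p(x)=p(cx)$. Downward induction using (\ref{step}) gives
\begin{equation}
\label{finiteerror}
d_n(\lambda_n(x,y),p(x)^{-1}p(y))\le100\eta_n\qquad(x,y\in S_n),
\end{equation}
and (T3) follows. Since empty charts are allowed, $p(S_n)=p(P)$. Given $x\in S_n$ and $u\in\Lambda_n$, we can thus choose $y\in S_n$ with $d_n(p(y),p(x)u)\le\eta_n$. By (\ref{finiteerror}), this $y$ witnesses (T5).
\end{proof}

We turn to quantifier elimination. Until the end of Proposition \ref{qe}, fix a model $M\models T$ with a position function $p$, a substructure $A\subseteq M$, and a model $B\models T_0$ which also has $A$ as a substructure.

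\begin{lemma}
\label{dense}
For each $n$ and each color in $D_n$, the positions of the elements of $S_n(M)$ of that color are dense in $G$.
\end{lemma}

\begin{proof}
Let $h\in G$, $m>n$ and $x\in S_m(M)$. Applying (T5) to $u=r_m(p(x)^{-1}h)$ and using (\ref{error}), we get $y\in S_m(M)$ with $d_m(p(y),h)\le202\eta_m$. By (T4) for empty charts, $y$ is an iterated core of an element of $S_n(M)$ of the given color, and this element has position $p(y)$. Now let $m\to\infty$.
\end{proof}

\begin{definition}
A \emph{placement} of a finite set $X\subseteq S_n(B)$ is a map $f:X\to S_n(M)$ which is the identity on $X\cap A$ and preserves $\chi$ and $\lambda_n$.
\end{definition}

A placement need not preserve charts. By (T2), the label of a pair depends only on the descriptions of its two members. So for $x\notin A$ we may replace $f(x)$ by any element with the same description. By (T4), it follows that if $X$ has a placement, then it has an injective one for which $f(X\setminus A)$ avoids any given finite set.

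\begin{lemma}
\label{lift}
Let $X\subseteq S_n(B)$ be finite, and suppose $c(X)$ has a placement. Then there are placements $f$ of $X$ and $f'$ of $c(X)$ such that $f'$ is injective and $cf(x)=f'(cx)$ for all $x\in X$.
\end{lemma}

\begin{proof}
Choose $f'$ injective and such that $f'(c(X)\setminus A)$ avoids $Y_w$ for every $w\in X\cap A$. For $x\in X\setminus A$, restrict the chart of $x$ to $c(X)$, and apply $f'$ to the core and to the remaining chart points. Keeping the color, we get a description in $M$, since $f'$ preserves colors and labels. Let $f(x)$ be an element with this description. For $x\in X\cap A$ put $f(x)=x$.

For all $x,y\in X$ we now have $cf(y)\in Y_{f(x)}$ if and only if $cy\in Y_x$, and in that case the chart values agree. For $x\notin A$ this holds by construction. For $x\in A$ it is trivial if $cy\in A$, and both conditions fail if $cy\notin A$. By (T2), $f$ preserves labels.
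\end{proof}

\begin{lemma}
\label{key}
For every $n$, every finite $X\subseteq S_n(B)$ has a placement.
\end{lemma}

\begin{proof}
We use induction on $m=|X\setminus A|$, for all $n$ at once. The case $m=0$ is trivial, so let $m>0$. By Lemma \ref{lift} we may replace $X$ by $c(X)$, which increases neither $|X|$ nor $m$. We may therefore assume that $n\ge|X|$. By the same lemma and the inductive hypothesis, we may also assume that $|c(X)\setminus A|=m$. Thus the elements of $X\setminus A$ have distinct cores, none of which lies in $A$.

The colors of these $m$ cores span an acyclic subgraph of $D_{n+1}$. Choose $z\in X\setminus A$ such that $\chi(cz)$ has no predecessor among them. By (D1), $cz\notin Y_w$ for $w\in X\setminus A$. The same holds for $w\in X\cap A$, since then $Y_w\subseteq A$. Put $X_0=X\setminus\{z\}$ and $Y=c(X_0)$, and define $\ell:Y\to\Lambda_n$ by
\[
\ell(y)=
\begin{cases}
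\ell_z(y)&\text{if }y\in Y_z,\\
r_n(\lambda_{n+1}(cz,y))&\text{otherwise.}
\end{cases}
\]
By the choice of $z$ and (T2),
\begin{equation}
\label{pattern}
\lambda_n(z,w)=\ell(cw)\qquad(w\in X_0).
\end{equation}

We claim that $\ell$ satisfies (D3). For two points of $Y_z$ this is inherited from $\ell_z$. By (D2) and (\ref{error}), the $d_n$-distance from $\ell(y)$ to $g(cz,y)$ is at most $91\eta_n$ if $y\in Y_z$, and at most $2\eta_n$ if $y\notin Y_z$. Also $g(cz,y)g(y,y')=g(cz,y')$. So if at least one of $y,y'$ is outside $Y_z$, then
\[
d_n(\ell(y)\lambda_{n+1}(y,y'),\ell(y'))\le(91+1+2)\eta_n\le100\eta_n,
\]
which proves the claim.

Since $|Y\setminus A|=m-1$, the set $Y$ has a placement. Lemma \ref{lift} gives placements $f$ of $X_0$ and $f'$ of $Y$, with $f'$ injective and $cf(w)=f'(cw)$. For $y\in Y$ put $h_y=p(f'y)\ell(y)^{-1}$. As $f'$ preserves labels, bi-invariance and the claim give
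\[
d_n(h_y,h_{y'})=d_n(\ell(y'),\ell(y)g(f'y,f'y'))\le101\eta_n.
\]
By Lemma \ref{center}, some $h\in G$ is within $80\eta_n$ of every $h_y$. By Fact \ref{digraph} and Lemma \ref{dense}, there is $b\in S_{n+1}(M)$ with $d_n(p(b),h)\le\eta_n$ and $\chi(b)\to\chi(y)$ for all $y\in Y$. Then
\[
d_n(\ell(y),\lambda_{n+1}(b,f'y))\le d_n(p(b),h_y)+\eta_n\le82\eta_n.
\]
So the color $\chi(z)$, the core $b$ and the chart $f'y\mapsto\ell(y)$, in any order, satisfy (D1)--(D3). The chart has at most $n$ points. By (T4) there is $z^*\in S_n(M)$ with this description.

For $w\in X_0$, the core of $f(w)$ lies in the chart of $z^*$. Hence $\lambda_n(z^*,f(w))=\ell(cw)=\lambda_n(z,w)$ by (\ref{pattern}). Setting $f(z)=z^*$ gives a placement of $X$.
\end{proof}

\begin{proposition}
\label{qe}
Every quantifier-free formula over $A$ which has a solution in $B$ has a solution in $M$. Consequently $T$ has quantifier elimination and is complete.
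\end{proposition}

\begin{proof}
Suppose the formula uses only symbols of level at most $k$. Choose a finite $X\subseteq B$ which contains its parameters and a solution, and which is closed under the function symbols of level at most $k$. Put $X_n=X\cap S_n(B)$. By Lemma \ref{key}, there is an injective placement $f_{k+1}$ of $X_{k+1}$.

Given an injective placement $f_{n+1}$ of $X_{n+1}$, transport by $f_{n+1}$ the entire description of each $x\in X_n$. Let $f_n(x)$ have the resulting description, taking $f_n(x)=x$ for $x\in A$. By (T4) we can make $f_n$ injective, and by (T2) it is a placement. This defines $f_k,\ldots,f_0$.

The symbols of level at most $k$ impose no structure on the remaining elements of $X$. Fix those which lie in $A$, and send the others to distinct unused elements of $S_{k+2}(M)$. The resulting map $X\to M$ is an embedding for the symbols in the formula and fixes its parameters. This proves the first assertion.

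Taking $B\models T$, we obtain the usual test for quantifier elimination. Since $A$ may be empty, back-and-forth between $\omega$-saturated models can start from the empty map, so $T$ is complete.
\end{proof}

By Lemma \ref{fmp} and completeness, $(F_N)$ has a zero-one law with limit theory $T$. From now on let $\mon$ be a monster model of $T$ with a position function $p$. By Proposition \ref{qe}, a small model of $T_0$ extending a substructure $A\subseteq\mon$ embeds in $\mon$ over $A$. Moreover, every isomorphism between small substructures of $\mon$ extends to an automorphism.

\begin{lemma}
\label{amalgam}
Let $U_1,\ldots,U_k$ be models of $T_0$ such that each $U_i\cap U_j$ is a common substructure of $U_i$ and $U_j$. Suppose they have position functions which agree on the intersections, and let $q$ be the union of these functions. Then $U=\bigcup_iU_i$ carries a model of $T_0$ which has each $U_i$ as a substructure and $q$ as a position function.

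If $k=2$ and $U_1\cap U_2=\emptyset$, we may take $\lambda_n(x,y)=[q(x)^{-1}q(y)]_n$ for all $x\in S_n(U_1)$ and $y\in S_n(U_2)$.
\end{lemma}

\begin{proof}
Only the labels remain to be defined. Call a pair of elements of the same level \emph{covered} if it lies in some $U_i$. Such a pair already has a label, and its pair of cores is covered too.

Let $x,y\in S_n(U)$. If $(c^jx,c^jy)$ is covered for some $j$, define the labels of the preceding pairs successively by (T2). Otherwise put $\lambda_n(x,y)=[q(x)^{-1}q(y)]_n$. In this second case $cy\notin Y_x$, since otherwise $(cx,cy)$ would lie in any $U_i$ containing $x$. Likewise $cx\notin Y_y$. So (T2) holds by Lemma \ref{rounding}.

In both cases, reversing the pair inverts its label. Conditions (D1)--(D3) for an element of $U_i$ involve only elements of $U_i$, so (T1) holds. Finally, in both cases $\lambda_{n+j}(c^jx,c^jy)$ tends to $q(x)^{-1}q(y)$. Thus $q$ is a position function, and (T3) holds by Lemma \ref{position}.
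\end{proof}

\begin{proposition}
\label{simple}
$T$ is simple, and $A$ is independent from $B$ over $C$ if and only if $\gen A\cap\gen B\subseteq\gen C$.
\end{proposition}

\begin{proof}
Write $A\perp_CB$ for this inclusion. We apply Fact \ref{kimpillay}. Since $\gen A=\bigcup_{a\in A}\gen a$ and each $\gen a$ is countable, invariance, symmetry, transitivity, finite character and local character are immediate.

For extension, let $C\subseteq B$ be small substructures and let $\bar a$ be a tuple. Take a copy of $\gen{C\bar a}$ over $C$ which meets $B$ exactly in $C$, and transport $p$ to it. Amalgamate it with $B$ by Lemma \ref{amalgam}, and embed the result in $\mon$ over $B$. The image $\bar a'$ of $\bar a$ satisfies $\bar a'\equiv_C\bar a$ and $\bar a'\perp_CB$.

For the independence theorem, let $M$, $B_i$ and $\bar a_i$ be as in Fact \ref{kimpillay}. We may take $B_1$ and $B_2$ to be substructures containing $M$. Put $A_i=\gen{M\bar a_i}$, so that $B_1\cap B_2=A_i\cap B_i=M$. The isomorphism $A_1\to A_2$ over $M$ taking $\bar a_1$ to $\bar a_2$ preserves $p$, by the uniqueness in Lemma \ref{position} and because $S_0(M)\neq\emptyset$. Let $A=\gen{M\bar a}$ be a common copy of the $A_i$ over $M$, meeting $B_1\cup B_2$ exactly in $M$.

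For $i=1,2$ give $U_i=A\cup B_i$ the structure and positions of $A_i\cup B_i$, and let $U_3=B_1\cup B_2$. The pairwise intersections are $A$, $B_1$ and $B_2$, so Lemma \ref{amalgam} applies. Embed the amalgam in $\mon$ over $U_3$. By quantifier elimination, the image of $\bar a$ is as required.
\end{proof}

For $\sigma\in\Aut(\mon)$, the map $p\circ\sigma$ is a position function. So there is a unique $\theta(\sigma)\in G$ with $p(\sigma x)=\theta(\sigma)p(x)$ for all $x\in\bigcup_nS_n$, and $\theta$ is a homomorphism.

\begin{lemma}
\label{theta}
\begin{enumerate}
\item $\theta$ is surjective.
\item Suppose $\theta(\sigma)=e$ and $A\subseteq\mon$ is a small substructure. Then some automorphism agrees with $\sigma$ on $A$ and fixes pointwise a conjugate of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $h\in G$, $x\in S_0$ and $A=\gen x$. Take a disjoint copy $A'$ of $A$, giving the copy of $a$ the position $hp(a)$. Amalgamate $A$ and $A'$, and embed the result in $\mon$ over $A$. By Lemma \ref{position}, the embedding preserves positions. Any automorphism extending the isomorphism $A\to A'$ is then sent to $h$ by $\theta$.

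2. Amalgamate $A\cup\sigma A$ with a disjoint copy $A'$ of $A$ as in the last sentence of Lemma \ref{amalgam}, and embed the result in $\mon$ over $A\cup\sigma A$. The label between an element of $A\cup\sigma A$ and an element of $A'$ of the same level depends only on their positions, and $p\circ\sigma=p$. So $\sigma|_A\cup\mathrm{id}_{A'}$ is an isomorphism from $A\cup A'$ to $\sigma A\cup A'$. Extend it to an automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have seen that $T$ is the limit theory of $(F_N)$, has quantifier elimination, and is simple.

An automorphism fixing a model fixes an element of $S_0$, so $\Autf(\mon)\subseteq\ker\theta$. Conversely, let $\theta(\sigma)=e$ and let $M\prec\mon$ be countable. Lemma \ref{theta} gives $\tau$ which fixes a conjugate of $M$ and is such that $\tau^{-1}\sigma$ fixes $M$. Thus $\sigma\in\Autf(\mon)$, and $\theta$ induces a group isomorphism $\Gal(T)\to G$.

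Fix $x\in S_0(M)$. Then $\theta(\sigma)=p(x)g(x,\sigma x)p(x)^{-1}$. By (\ref{error}), $g$ is a uniform limit of locally constant functions of the type of its arguments. So $\theta(\sigma)$ is a continuous function of $\tp(\sigma x/M)$. By Fact \ref{lascar}, our isomorphism is a continuous bijection from a compact space to a Hausdorff space, and hence a homeomorphism.

If $G$ is not profinite, choose $\sigma$ such that $\theta(\sigma)\ne e$ lies in the identity component of $G$. Then $\sigma$ fixes $\acl(\emptyset)$, so $x$ and $\sigma x$ have the same strong type. They have different positions, and hence different Lascar strong types.

Finally, the equivalence relation $p(y)=p(z)$ on $S_0$ is defined by the conditions $d_n(\lambda_n(c^ny,c^nz),e)\le100\eta_n$ for $n\in\omega$. It has at most $2^{\aleph_0}$ classes, so the class of $x$ is a bounded hyperimaginary. If it were eliminated, the imaginaries eliminating it would have small orbits and so would lie in $\acl(\emptyset)$. This is impossible, since $\sigma$ moves the class.
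\end{proof}

\section{Additional Results}

Our first aim is to replace the infinite language $L$ by the language of graphs. We use a familiar coding by long paths. The part of the limit graph coming from nonstandard levels then falls apart into very simple trees.

\begin{proposition}
\label{graphs}
There is a sequence of finite graphs with a zero-one law whose limit theory is simple and has Lascar group topologically isomorphic to $G$. The second paragraph of Theorem \ref{main} also holds for this theory.
\end{proposition}

\begin{proof}
Replace each function symbol of level $n$ by its graph restricted to $S_n\times S_{n+1}$, and each unary predicate by the corresponding subset of the diagonal. List the resulting binary relations as $R_0,R_1,\ldots$. Each level meets only finitely many of them.

For an $L$-structure $M=\bigcup_nS_n(M)$, form a graph $\Gamma(M)$ by adding to $M$ a \emph{$j$-link} for every $j$ and every $(x,y)\in R_j$. This is a path of length $3j+6$ from $x$ to $y$, with new inner vertices, and with a leaf attached to the vertex $j+2$ steps along from $x$. In $\Gamma(F_N)$, the elements of $F_N$ have degree at least $2N\ge4$, because every pair in a level has a label. All other vertices have degree at most $3$. So $F_N$ is uniformly definable in $\Gamma(F_N)$, and each new vertex of a $j$-link is interdefinable with the pair of ends of that link.

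Let $\Delta$ be a monster model of the theory of any non-principal ultraproduct of the graphs $\Gamma(F_N)$. Its vertices of degree at least $4$ carry a saturated model of $T$, which we identify with $\mon$. Put $\mon_0=\bigcup_nS_n(\mon)$. Since each level meets only finitely many $R_j$, the subgraph $\Gamma(\mon_0)$ is a union of components of $\Delta$. Let $J$ be the union of the other components.

In $\Gamma(F_N)$, a cycle of length at most $k$, or a path of length at most $k$ between distinct vertices of degree at least $3$, uses only $j$-links with $j<k$. Hence each component of $J$ is a tree with at most one vertex of degree at least $3$. Also, in $\Delta$ every leaf is adjacent to a vertex of degree $3$, every vertex of degree $3$ is adjacent to exactly one leaf, and all degrees above $3$ are infinite. So each component of $J$ is of one of three kinds:
\begin{itemize}
\item a two-way infinite path;
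\item a two-way infinite path with one leaf attached;
\item infinitely many rays with a common initial vertex.
\end{itemize}
By saturation each kind occurs $\kappa$ times, and each component of the third kind has $\kappa$ rays. This determines $\Delta$ up to isomorphism, independently of the ultrafilter, and so proves the zero-one law. The same description applies to the saturated model of $\mathrm{Th}(J)$ of size $\kappa$, so $J$ is saturated. It is stable, as is every forest \cite{pz}. Moreover,
\[
\Aut(\Delta)=\Aut(\mon_0)\times\Aut(J),
\]
and every automorphism of $\mon_0$ extends to $\mon$.

We check simplicity. A tuple $\bar a$ from $\Delta$ is interdefinable with $\bar a^0\bar a^1$, where $\bar a^0$ lists its entries in $\mon_0$ and the ends of the links containing its other entries in $\Gamma(\mon_0)$, and $\bar a^1$ lists its entries in $J$. Let $\bar a$ be finite and let $B$ be a small enumerated set. As $\mon$ and $J$ are simple, there is a countable $C\subseteq B$ such that $\tp(\bar a^s/B^s)$ does not divide over $C^s$, in $\mon$ for $s=0$ and in $J$ for $s=1$.

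Let $(B_i)$ be a $C$-indiscernible sequence starting with $B$. Then each $(B_i^s)$ is $C^s$-indiscernible in the corresponding structure. So there are tuples $\bar b^s$ with $\bar b^sB_i^s\equiv\bar a^sB^s$ for all $i$. The product decomposition of $\Aut(\Delta)$ gives $\bar b^0\bar b^1B_i\equiv\bar a^0\bar a^1B$ in $\Delta$ for all $i$. Therefore $\tp(\bar a/B)$ does not divide over $C$, and $\mathrm{Th}(\Delta)$ is simple.

Through the first factor, $\theta$ defines a surjection $\Aut(\Delta)\to G$ which is trivial on $\Autf(\Delta)$. Let $\sigma=(\sigma_0,\sigma_1)$ be in its kernel, and let $\Delta_0\prec\Delta$ be countable. Write $\Delta_0=\Gamma(A)\cup J_0$ with $A\subseteq\mon_0$ and $J_0\subseteq J$. By Lemma \ref{theta}, some $\tau_0\in\Aut(\mon_0)$ agrees with $\sigma_0$ on $A$ and fixes pointwise a conjugate $A'$ of $A$. Choose a conjugate $J'$ of $J_0$ in components which do not meet $J_0\cup\sigma_1J_0$. Since there are $\kappa$ components of each kind, some $\tau_1\in\Aut(J)$ agrees with $\sigma_1$ on $J_0$ and fixes $J'$ pointwise.

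Now $\tau=(\tau_0,\tau_1)$ fixes the conjugate $\Gamma(A')\cup J'$ of $\Delta_0$, and $\tau^{-1}\sigma$ fixes $\Delta_0$. So the kernel is $\Autf(\Delta)$. The last three paragraphs of the proof of Theorem \ref{main} apply without change.
\end{proof}

Together with Fact \ref{lascar}, this gives a complete list of the possible groups.

\begin{corollary}
A topological group is the Lascar group of a simple pseudofinite theory of graphs if and only if it is compact and metrizable.
\end{corollary}

Finally we ask when the Lascar group is already visible in the finite structures. Suppose $M=\prod_{\mathcal U}F_N$ is an ultraproduct of finite structures. The group $\prod_{\mathcal U}\Aut(F_N)$ acts on $M$, and any two extensions to the monster model of an automorphism of $M$ have the same class in $\Gal(\mathrm{Th}(M))$. This defines a homomorphism
\[
\pi:\prod\nolimits_{\mathcal U}\Aut(F_N)\longrightarrow\Gal(\mathrm{Th}(M)).
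\]

\begin{fact}[\cite{nst}]
\label{nst}
If an ultraproduct of finite groups has a homomorphism with dense image into a compact Hausdorff group, then the identity component of that compact group is abelian.
\end{fact}

\begin{proposition}
\label{symmetry}
Suppose $G$ is connected. Then $G$ is abelian if and only if there is an ultraproduct of finite structures whose theory is simple with Lascar group $G$, and for which $\pi$ is surjective.
\end{proposition}

\begin{proof}
If $\pi$ is surjective then $G$ is abelian, by Fact \ref{nst}.

Suppose $G$ is abelian, and let $\rho_N$ be as in the proof of Lemma \ref{center}. Then $\rho_N(G)$ is a torus, so it has an $\eta_N$-dense finite subgroup $P_N$ of odd order. Choose a map $s_N:P_N\to G$ such that $\rho_Ns_N$ is the identity, $s_N(1)=e$, and $s_N(x^{-1})=s_N(x)^{-1}$. This is possible because $P_N$ has no element of order two. With $p=s_N$ and $\lambda(x,y)=r_N(s_N(x^{-1}y))$, the set $P_N$ is an $N$-seed. Let $F_N$ be the structures built from these seeds, and let $M\models T$ be a non-principal ultraproduct of them.

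Translation by $k\in P_N$ preserves $\lambda$. It therefore induces, one level at a time, an automorphism of $F_N$, and this automorphism multiplies $\rho_N(p(x))$ by $k$ for every $x\in F_N$. Given $h\in G$, choose $k_N\in P_N$ within $\eta_N$ of $\rho_N(h)$. Let $\sigma$ be the ultraproduct of the corresponding automorphisms. For $x\in S_0(M)$, the estimate (\ref{finiteerror}) gives
\[
d_n(\lambda_n(c^nx,c^n\sigma x),h)\le101\eta_n\qquad\text{for all }n.
\]
Hence $g(x,\sigma x)=h$. As $G$ is abelian, $\theta$ sends every extension of $\sigma$ to $h$. So $\pi$ is surjective.
\end{proof}

\begin{thebibliography}{99}

\bibitem{noehi}
\emph{A simple theory without elimination of hyperimaginaries}, preprint, arXiv:2612.21280 (2026).

\bibitem{digraphs}
Y. Anbalagan, H. Huang, S. Lovett, S. Norin, A. Vetta and H. Wu, \emph{Large supports are required for well-supported Nash equilibria}, APPROX/RANDOM 2015, LIPIcs 40 (2015).

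\bibitem{buechler}
S. Buechler, \emph{Lascar strong types in some simple theories}, J. Symbolic Logic 64 (1999).

\bibitem{bpw}
S. Buechler, A. Pillay and F. Wagner, \emph{Supersimple theories}, J. Amer. Math. Soc. 14 (2001).

\bibitem{casanovas}
E. Casanovas, \emph{The number of types in simple theories}, Ann. Pure Appl. Logic 98 (1999).

\bibitem{ch}
G. Cherlin and E. Hrushovski, \emph{Finite Structures with Few Types}, Annals of Mathematics Studies 152, Princeton University Press, 2003.

\bibitem{gms}
D. Garc\'ia, D. Macpherson and C. Steinhorn, \emph{Pseudofinite structures and simplicity}, J. Math. Log. 15 (2015).

\bibitem{hkp}
B. Hart, B. Kim and A. Pillay, \emph{Coordinatisation and canonical bases in simple theories}, J. Symbolic Logic 65 (2000).

\bibitem{kp}
B. Kim and A. Pillay, \emph{Simple theories}, Ann. Pure Appl. Logic 88 (1997).

\bibitem{lp}
D. Lascar and A. Pillay, \emph{Hyperimaginaries and automorphism groups}, J. Symbolic Logic 66 (2001).

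\bibitem{lockhart}
C. M. Lockhart, \emph{Fra\"iss\'e limits of hereditary classes with free amalgamation are pseudofinite}, preprint, arXiv:2612.25841 (2026).

\bibitem{ms}
D. Macpherson and C. Steinhorn, \emph{One-dimensional asymptotic classes of finite structures}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{nst}
N. Nikolov, J. Schneider and A. Thom, \emph{Some remarks on finitarily approximable groups}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{pz}
K.-P. Podewski and M. Ziegler, \emph{Stable graphs}, Fund. Math. 100 (1978).

\bibitem{pw}
M. Pourmahdian and F. Wagner, \emph{A simple positive Robinson theory with Lstp $\neq$ stp}, in \emph{Logic in Tehran}, Lecture Notes in Logic 26 (2006).

\bibitem{ziegler}
M. Ziegler, \emph{Introduction to the Lascar group}, in \emph{Tits Buildings and the Model Theory of Groups}, London Math. Soc. Lecture Note Series 291 (2002).

\end{thebibliography}

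\end{document}
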